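# Volume growth, curvature decay and holomorphic functions on Kähler manifolds with positive bisectional curvature

Claude

*Autonomous unpublished manuscript*

## §1 Introduction

In [C-N], Huai-Dong Cao and Lei Ni proved a matrix Li-Yau-Hamilton estimate on a complete Kähler manifold $M^m$ with nonnegative holomorphic bisectional curvature. It implies that every positive solution $u$ of the heat equation satisfies
$$u_{\alpha\bar\beta}+\frac ut\,g_{\alpha\bar\beta}\ge 0, \tag{1.1}$$
and that the distance function $d$ from a point $o$ satisfies
$$(d^2)_{\alpha\bar\beta}\le g_{\alpha\bar\beta}. \tag{1.2}$$
Soon afterwards Ni [N] applied (1.1) to the function theory of $M$. A central question in that subject is how the growth of volume, the decay of curvature and the growth of holomorphic functions determine one another.

Let $M$ be noncompact with positive bisectional curvature. Write $B(r)$ for the ball of radius $r$ about $o$, $V(r)$ for its volume, and $k(r)$ for the average of the scalar curvature $R$ over it. Chen and Zhu [C-Z] showed that $V(r)\ge cr^m$ and $k(r)\le C/r$. At the other extreme, Ni conjectured that three conditions are equivalent: $V(r)\ge cr^{2m}$, $k(r)=O(r^{-2})$, and the existence of a nonconstant holomorphic function of polynomial growth. This is now a theorem, by the work of Liu [Li2, Li3] together with that of Ni and Ni-Tam; see [C-L, Theorem 1.1]. Intermediate volume growth does occur [W-Z], but we know of no general result that determines the curvature decay in that range.

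In this paper we find the relation for every rate of growth. Our main result says that, up to logarithms, the average scalar curvature equals $V^{-1/m}$.

**Theorem 1.1.** *Let $M^m$ be a complete noncompact Kähler manifold with positive holomorphic bisectional curvature. Then there is a constant $C$ such that for all $r\ge2$,*
$$\frac1{C(\log r)^2}\le k(r)\,V(r)^{1/m}\le C\log r. \tag{1.3}$$

No curvature bound and no assumption on the volume are needed. In particular, $V(r)=r^{\beta+o(1)}$ if and only if $k(r)=r^{-\beta/m+o(1)}$. Some positivity is necessary: the product of a cigar with $\mathbb C$ has $V\approx r^3$ and $k\approx 1/r$.

Our proofs use only the following hypothesis, and all results of the paper hold under it.

**(H)** *$M$ is complete and noncompact, its bisectional curvature is nonnegative everywhere and positive at $o$, and its Kähler form is $\omega=i\partial\bar\partial w$ for some smooth function $w$.*

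Nothing is assumed about the growth of $w$. The recent preprint [O] proves Yau's conjecture that a complete noncompact Kähler manifold with positive bisectional curvature is biholomorphic to $\mathbb C^m$. Such a manifold therefore satisfies (H), and this is our only use of [O]. For positive sectional curvature (H) is classical, since $M$ is then Stein [G-W] and contractible.

Theorem 1.1 comes from a sharper estimate for the heat flow of the scalar curvature. Let $H(x,y,t)$ be the heat kernel and $P_t$ the heat semigroup, and put
$$a(r)=\frac{r^2}{V(r)^{1/m}},\qquad S(t)=P_tR(o),\qquad N(r)=\int_0^{r^2}S(t)\,dt .$$

**Theorem 1.2.** *Let $M$ be as in Theorem 1.1. Then for $r\ge2$ and $1\le s\le r$,*
$$C^{-1}a(s)\log\frac{2r}s\le N(r)\le C\,a(r)\log r. \tag{1.4}$$

As a first consequence, the logarithms disappear when $a$ varies slowly.

**Corollary 1.1.** *For $r\ge2$,*
$$C^{-1}\max\Big\{a(\sqrt r),\frac{a(r)}{\log r}\Big\}\le r^2S(r^2)\le C\min\big\{a(r^2),\,a(r)\log r\big\}. \tag{1.5}$$

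*Proof of Corollary 1.1.* By Lemma 3.1 below, $tS(t)$ is nondecreasing. Hence $2r^2S(r^2)\log(r'/r)\le N(r')$ for $r'>r$. Taking $r'=r^2$ and $r'=2r$ gives the upper bound. Also
$$N(r)\le N(1)+2r^2S(r^2)\log r\le Cr^2S(r^2)\log r .$$
Taking $s=\sqrt r$ and $s=r$ in (1.4) gives the lower bound. ∎

The volume also determines the growth of holomorphic functions. Recall that the order of $f$ is $\limsup_{r\to\infty}\log\log\sup_{B(r)}|f|\,/\log r$.

**Theorem 1.3.** *Let $M$ be as in Theorem 1.1.*

*(i) For each nonconstant plurisubharmonic function $u$ there is a constant $C$ such that*
$$\sup_{B(r)}u\ge C^{-1}a(s)\log\frac{2r}s-C\qquad(1\le s\le r).$$

*(ii) Suppose $V(r)\ge cr^\beta$ for $r\ge1$, where $m\le\beta\le2m$. Then there are holomorphic functions $f_1,\dots,f_m$ on $M$ which form coordinates near $o$ and satisfy $\log|f_j|\le Cr^{2-\beta/m}\log r$ on $B(r)$ for $r\ge2$.*

*(iii) The least order of a nonconstant holomorphic function on $M$ is attained, and it equals*
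$$2-\frac1m\liminf_{r\to\infty}\frac{\log V(r)}{\log r}.$$

The case of bounded $a$ in Corollary 1.1 and Theorem 1.3 is Ni's conjecture, which is thus the endpoint of a general law.

Finally, let $\rho$ be the Ricci form. Following a problem of Yau, Yang [Y] asked whether $\int_{B(r)}\rho^j\wedge\omega^{m-j}=O(r^{2m-2j})$; see also [L-Z]. For $j=m$ and positive bisectional curvature this was proved by Datar, Pingali and Seshadri [D-P-S].

**Theorem 1.4.** *Let $M$ be as in Theorem 1.1, and suppose that $R$ grows at most polynomially. Then for $1\le j\le m$ and $r\ge2$,*
$$\int_{B(r)}\rho^j\wedge\omega^{m-j}\le C\,V(r)^{1-j/m}(\log r)^{2j}.$$

For such manifolds the conjectured bound therefore holds up to a logarithmic factor. It holds in full for all $j<m$ if $V(r)=O(r^{2m-\epsilon})$ for some $\epsilon>0$.

The main new step is the upper bound in (1.4). We use $\omega/V(r)^{1/m}$ as the curvature of a line bundle, and find a section that is large somewhere in $B(r)$ and vanishes to high order at $o$. The curvature near $o$ then converts this vanishing into strict plurisubharmonicity, uniformly in $r$. Several ingredients are borrowed:

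- peak sections from Tian [T], together with the classical Poincaré-Siegel count of jets;
- the second variation argument of Wu [W], in the spirit of Demailly's regularization [D2];
- Liu's three circle argument [Li1];
- the use of holomorphic $m$-forms to bound the scalar curvature, as in [C-Z] and [N-T1].

The lower bound refines the integration by parts in [C-Z] by means of (1.1).

## §2 The Upper Bound

From now on we assume (H). We write $\omega=ig_{\alpha\bar\beta}dz^\alpha\wedge d\bar z^\beta$ and $\Delta=g^{\alpha\bar\beta}\partial_\alpha\partial_{\bar\beta}$, with distances normalized so that $d^2=|z|^2$ on $\mathbb C^m$. Unless we say otherwise, $C$ depends only on $(M,g,o)$ and $w$. Fix holomorphic coordinates $z$ centered at $o$ with $\{|z|<1\}$ relatively compact in $B(1)$.

We first collect some standard facts. By the Bishop-Gromov inequality, $a$ is nondecreasing. Clearly $a(\lambda r)\le\lambda^2a(r)$ for $\lambda\ge1$. By [L-Y],
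$$\frac{e^{-Cd^2(x,y)/t}}{C\operatorname{Vol}B(x,\sqrt t)}\le H(x,y,t)\le\frac{Ce^{-d^2(x,y)/Ct}}{\operatorname{Vol}B(x,\sqrt t)} . \tag{2.1}$$
By [L-Y] and [S-Z], for $f\ge0$ and $d(x,y)\le\sqrt t$,
$$P_tf(x)\le CP_{2t}f(y),\qquad |\nabla_xH(x,\cdot,t)|\le Ct^{-1/2}H(x,\cdot,Ct). \tag{2.2}$$
If $F\ge0$ satisfies $\Delta F\ge-\lambda F$ with $\lambda\ge1$, then
$$F(x)\le C\lambda^m(1+d(x))^{2m}\int_{B(x,1)}F . \tag{2.3}$$
This follows from volume comparison and the mean value inequality of [L-T], applied to $e^{-\lambda t}F$ on a ball of radius $\lambda^{-1/2}$.

We also use the $L^2$ estimate on complete Kähler manifolds [D1]. Let $\varphi$ be plurisubharmonic on $M$. Let $\theta$ be a $\bar\partial$-closed $(m,1)$-form with compact support in an open set where $i\partial\bar\partial\varphi\ge c\,\omega$, $c>0$. Then there is a solution of
$$\bar\partial v=\theta,\qquad \int_M|v|^2e^{-\varphi}\le\frac Cc\int_M|\theta|^2e^{-\varphi}. \tag{2.4}$$
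Since $\rho\ge0$, the same holds for $(0,1)$-forms.

Our first lemma turns growth into strict plurisubharmonicity.

**Lemma 2.1.** *Suppose the bisectional curvature is positive on the closure of $B(2b)$, and let $\varrho\ge4b$. Then there is $\delta>0$ with the following property. Let $\epsilon\ge0$, and let $u$ be quasi-plurisubharmonic with*
$$i\partial\bar\partial u\ge-\epsilon\omega,\qquad \sup_{B(2b)}u<\sup_{B(\varrho)}u-1 .$$
*Then there is a continuous function $\tilde u$ such that*
$$i\partial\bar\partial\tilde u\ge-\epsilon\omega\ \text{ on }M,\qquad i\partial\bar\partial\tilde u\ge(\delta-\epsilon)\omega\ \text{ on }B(b),$$
$$\tilde u(x)\le\sup_{B(x,2\varrho)}u,\qquad \inf_{B(b)}\tilde u\ge\sup_{B(\varrho)}u-1 .$$

*Proof.* Let $G(E)=E/(4\varrho^2-E)$, and define
$$\tilde u(x)=\sup_{d(x,y)<2\varrho}\big(u(y)-G(d^2(x,y))\big).$$
The supremum is attained, and the maximizing points stay away from $d(x,y)=2\varrho$, locally uniformly in $x$. So $\tilde u$ is locally Lipschitz. The upper bound for $\tilde u$ is clear. The lower bound holds because $G((5\varrho/4)^2)<1$. It also shows that for $x\in B(b)$ no maximizing point lies in $B(2b)$.

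It suffices to prove the Hessian inequalities for $C^2$ functions touching $\tilde u$ from above. Let $h$ touch $\tilde u$ from above at $x$, and let $y$ be a maximizing point. Let $\gamma:[0,1]\to M$ be a minimal geodesic from $x$ to $y$, of length $\ell$. For $v\in T_xM$ let $v(s)$ be its parallel translate along $\gamma$, and let $E(v)$ be the energy $\int_0^1|\partial_s\gamma_v|^2ds$ of the curve $\gamma_v(s)=\exp_{\gamma(s)}v(s)$. For small $v$,
$$u(\exp_yv(1))\le h(\exp_xv)+G(E(v)),$$
with equality at $v=0$. So the right side defines a function touching $u$ from above at $y$.

The first variation of $E$ vanishes at $0$. Its second variation is $-2\int_0^1 \mathrm{Rm}(v,\gamma',\gamma',v)\,ds$. Adding the Hessians in the directions $v$ and $Jv$, we get
$$h_{\alpha\bar\beta}v^\alpha\bar v^\beta\ge-\epsilon|v|^2+\frac{G'(\ell^2)}2\int_0^1\big(\mathrm{Rm}(v,\gamma',\gamma',v)+\mathrm{Rm}(Jv,\gamma',\gamma',Jv)\big)ds .$$
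The integrand is the bisectional curvature of $v$ and $\gamma'$, so it is nonnegative.

If $x\in B(b)$, then $\ell\ge b$ and $\gamma([0,b/\ell])\subset B(2b)$. The integral is then at least $\kappa b^2|v|^2$, where $\kappa>0$ is a lower bound for the bisectional curvature on $B(2b)$. Since $G'\ge1/(4\varrho^2)$, we may take $\delta=\kappa b^2/(8\varrho^2)$. ∎

For the rest of this section fix $r\ge2$ and put
$$\epsilon=V(r)^{-1/m},\qquad\text{so that}\qquad \epsilon r^2=a(r),\quad \epsilon\le C .$$

**Lemma 2.2.** *There are an integer $p$ and a holomorphic $m$-form $\sigma$ such that $\psi=p^{-1}\log\big(|\sigma|^2e^{-p\epsilon w}\big)$ satisfies*
$$i\partial\bar\partial\psi\ge-\epsilon\omega,\qquad \psi\le1+\frac{d^2}{r^2},\qquad\sup_{B(r)}\psi\ge0, \tag{2.5}$$
*and $\psi\le\frac1{16}\log|z|^2+O(1)$ near $o$.*

*Proof.* Let $\mathcal H_p$ be the space of holomorphic $m$-forms with $\|\sigma\|^2=\int_M|\sigma|^2e^{-p\epsilon w}<\infty$. Let
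$$K_p=\sum_j|\sigma_j|^2e^{-p\epsilon w}=\sup_{\|\sigma\|=1}|\sigma|^2e^{-p\epsilon w}$$
be its Bergman function, where $\{\sigma_j\}$ is an orthonormal basis. At every point $x$,
$$\liminf_{p\to\infty}p^{-m}K_p(x)\ge(\epsilon/\pi)^m . \tag{2.6}$$
To see this, choose coordinates $\zeta$ centered at $x$ and a local holomorphic function $h$ with $w=2\operatorname{Re}h+|\zeta|^2+O(|\zeta|^3)$. For a cut-off function $\chi$ with small support, equal to $1$ near $x$, consider $\chi e^{p\epsilon h}d\zeta^1\wedge\dots\wedge d\zeta^m$. The ratio of its weighted square norm at $x$ to its $\|\cdot\|^2$ is asymptotic to $(p\epsilon/\pi)^m$, and its $\bar\partial$ is exponentially small in $p$. The correction given by (2.4) is exponentially small in $L^2$. It is holomorphic near $x$, so it is also exponentially small at $x$. This proves (2.6).

By Fatou's lemma and the choice of $\epsilon$, for large $p$ we have
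$$\int_{B(r)}K_p\ge\tfrac12(p/\pi)^m .$$
Let $\mathcal H_p'$ be the subspace of forms vanishing at $o$ to order at least $p/16$, and let $K_p'$ be its Bergman function. For large $p$,
$$\int_M(K_p-K'_p)=\operatorname{codim}\mathcal H'_p\le\frac{(p/16+m)^m}{m!}\le\tfrac14(p/\pi)^m .$$
Hence $\int_{B(r)}K_p'\ge\frac14(p/\pi)^m>V(r)$ when $p$ is large. So there is $\sigma\in\mathcal H_p'$ with $\|\sigma\|=1$ and $|\sigma|^2e^{-p\epsilon w}\ge1$ at some point of $B(r)$.

By the Poincaré-Lelong formula, $i\partial\bar\partial\psi\ge p^{-1}\rho-\epsilon\omega\ge-\epsilon\omega$. Applying (2.3) to $e^{p\psi}$ gives
$$\psi\le p^{-1}\log\big(Cp^m(1+d)^{2m}\big).$$
This is at most $1+d^2/r^2$ when $p$ is large. ∎

Next we show that $\psi$ is not too negative near $o$.

**Lemma 2.3.** $\ \sup_{B(1)}\psi\ge-Ca(r)\log r$.

*Proof.* Let $D=-\sup_{B(1)}\psi$. We may assume $D>0$. Put
$$h(s)=-D+\lambda\log s-2\epsilon(s^2-1),$$
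with $\lambda$ chosen so that $h(2r)=5$. Then $D\le\lambda\log 2r$. It therefore suffices to prove $\lambda\le Ca(r)$, and we may assume $\lambda>16a(r)$. In that case $h'>0$ on $[1,2r]$.

By (2.5), $\psi\le h(d)$ on the boundary of the annulus $\{1\le d\le2r\}$. Suppose that $\psi-h(d)$ has a positive maximum inside. The function $\psi$ is smooth at that point. If $d$ is smooth there too, let $e_1$ be the unit $(1,0)$ vector in the direction of $\nabla d$. By (1.2), $d_{1\bar1}\le1/(4d)$. Hence
$$-\epsilon\le\psi_{1\bar1}\le\tfrac14\big(h''(d)+h'(d)/d\big)=-2\epsilon,$$
a contradiction. At a cut point, Calabi's trick of moving $o$ slightly along a minimal geodesic gives the same contradiction.

Thus $\psi\le h(d)$ on the annulus. Since $\sup_{B(r)}\psi\ge0>-D$, we obtain
$$0\le h(r)=5-\lambda\log2+6a(r).$$
As $a(r)\ge a(1)>0$, this gives $\lambda\le Ca(r)$. ∎

*Proof of Theorem 1.2 (The upper bound).* The function $\psi+\epsilon w$ is plurisubharmonic, with a pole at $o$ as in Lemma 2.2. Since $\epsilon\le C$, the Schwarz lemma on $\{|z|<1\}$ gives
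$$\psi\le\sup_{B(1)}\psi+\tfrac1{16}\log|z|^2+C\qquad\text{on }\{|z|<1\}.$$
So we can fix a small $b\le1/4$, independent of $r$, such that $B(2b)\subset\{|z|<1\}$ and Lemma 2.1 applies to $\psi$ with $\varrho=1$. We get $\tilde\psi$ and a constant $\delta>0$ independent of $r$ such that $\tilde\psi+\epsilon w$ is plurisubharmonic and $i\partial\bar\partial(\tilde\psi+\epsilon w)\ge\delta\omega$ on $B(b)$. By (2.5) and Lemma 2.3,
$$\tilde\psi\le C\Big(1+\frac{d^2}{r^2}\Big),\qquad\inf_{B(b)}\tilde\psi\ge-Ca(r)\log r. \tag{2.7}$$

Fix a cut-off function $\chi$ supported in $B(b)$ and equal to $1$ near $o$. Choose $q$, independent of $r$, so large that
$$\varphi=q(\tilde\psi+\epsilon w)+m\chi\log|z|^2$$
is plurisubharmonic and satisfies $i\partial\bar\partial\varphi\ge\omega$ on $B(b)$. Write $dz=dz^1\wedge\dots\wedge dz^m$, and solve $\bar\partial v=\bar\partial(\chi\,dz)$ by (2.4). Since $e^{-\varphi}$ is not integrable at $o$, we have $v(o)=0$. So $\tau=\chi\,dz-v$ is a holomorphic $m$-form with $\tau(o)=dz$, and by (2.7),
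$$\int_M|\tau|^2e^{-q(\tilde\psi+\epsilon w)}\le e^{Ca(r)\log r}.$$

Let $U=\log\big(|\tau|^2e^{-q\epsilon w}\big)$. Then $U(o)\ge-C$, and away from the zeros of $\tau$,
$$\Delta U=R-mq\epsilon .$$
Applying (2.3) to $e^U$ and using (2.7), we find
$$U\le A\Big(1+\frac{d^2}{r^2}\Big),\qquad A=Ca(r)\log r .$$

Let $\Omega\ni o$ be a smooth bounded domain, with Dirichlet heat semigroup $P^\Omega_t$. The function
$$Z=U-mq\epsilon t+\int_0^tP_s^\Omega R\,ds$$
solves the heat equation away from the zeros of $\tau$, where it equals $-\infty$. Since $\Delta d^2\le m$, the function $W=A\big(1+(d^2+2mt)/r^2\big)$ is a strict supersolution in the barrier sense. We have $Z\le W$ on the parabolic boundary, so $Z\le W$ on $\Omega\times[0,r^2]$. Evaluating at $(o,r^2)$ and letting $\Omega$ exhaust $M$, we conclude that
$$N(r)\le(2m+1)A+mq\,a(r)+C\le Ca(r)\log r .\qquad∎$$

In particular, (2.1) gives
$$r^2k(r)\le CN(2r)\le Ca(r)\log r. \tag{2.8}$$
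This is the upper bound in Theorem 1.1.

## §3 The Lower Bound

We now bring in the matrix estimate (1.1). Let $T$ be a closed positive current of bidegree $(p,p)$ whose mass in $B(r)$ grows at most polynomially. Fix a point $x_0$, write $H=H(x_0,\cdot,t)$, and put
$$\Lambda_T=\frac{T\wedge\omega^{m-p}}{(m-p)!},\qquad\Theta_T(t)=t^p\int_MH\,\Lambda_T .$$
The monotonicity statement below goes back to Ni [N]. Products of currents are taken in the sense of Bedford and Taylor [B-T].

**Lemma 3.1.** *The function $\Theta_T$ is nondecreasing. Moreover, let $p<m$, and let $u\ge0$ be continuous with compact support and $\gamma=\epsilon\omega+i\partial\bar\partial u\ge0$. Then for $0<t_1<t_2$,*
$$\Theta_{\gamma\wedge T}(t_1)\log\frac{t_2}{t_1}\le\big(\sup u+m\epsilon t_2\big)\,\Theta_T(t_2). \tag{3.1}$$

*Proof.* By (1.1), the form $\alpha=i\partial\bar\partial H+H\omega/t$ is nonnegative. Its trace is $\partial_tH+mH/t$. Hence $t^mH$ is nondecreasing, which settles the case $p=m$.

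Let $q=m-p\ge1$. Diagonalizing $\alpha$ shows that
$$(\operatorname{tr}\alpha)\frac{\omega^q}{q!}-\alpha\wedge\frac{\omega^{q-1}}{(q-1)!}$$
is strongly positive. Wedging with $T$, we obtain
$$t^p\,i\partial\bar\partial H\wedge T\wedge\frac{\omega^{q-1}}{(q-1)!}\le\partial_t(t^pH)\,\Lambda_T. \tag{3.2}$$
Integrate (3.2) against exhausting cut-off functions with bounded gradient. The left side tends to zero, by one integration by parts, (2.1) and (2.2). So $\Theta_T$ is nondecreasing.

Integrating (3.2) against $u$ instead gives
$$\frac{\Theta_{\gamma\wedge T}(t)}t\le q\epsilon\,\Theta_T(t)+\frac d{dt}\Big(t^p\int_MuH\Lambda_T\Big).$$
Now integrate over $[t_1,t_2]$ and use the monotonicity of $\Theta_T$ and $\Theta_{\gamma\wedge T}$. ∎

By (2.8) the lemma applies to $T=\rho$. So $tP_tR(x_0)$ is nondecreasing in $t$ for every $x_0$.

Iterating (3.1) gives a Chern-Levine-Nirenberg inequality with a logarithmic gain.

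**Lemma 3.2.** *Let $0<b\le s\le r/2$. Let $u$ be continuous on the closure of $B(r)$, and suppose $i\partial\bar\partial u\ge\theta-\epsilon\omega$ in $B(r)$, where $\epsilon\ge0$ and $\theta$ is a continuous nonnegative $(1,1)$-form. If $A>0$ and*
$$A\ge\sup_{B(r)}u-\inf_{B(b)}u+\epsilon r^2,$$
*then for $1\le j\le m$,*
$$\int_{B(b)}\theta^j\wedge\omega^{m-j}\le C(m)\,\frac{V(s)}{s^{2j}}\Big(\frac A{\log(r/s)}\Big)^j. \tag{3.3}$$

*Proof.* Put
$$\hat u=\max\Big\{u-\inf_{B(b)}u+2A-\frac{4Ad^2}{r^2},\ 0\Big\}.$$
This function is positive on $B(b)$, is at most $3A$, and vanishes near $\partial B(r)$. Extend it by zero. By (1.2), the current
$$\gamma=\frac{5A}{r^2}\,\omega+i\partial\bar\partial\hat u$$
is positive on $M$, and $\gamma\ge\theta$ on $B(b)$. Mollifying the potential in local coordinates shows that $\gamma^j\ge\theta^j$ on $B(b)$.

Take $x_0=o$ and $t_l=s^2(r/s)^{2l/j}$ for $0\le l\le j$. For $l<j$, (3.1) gives
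$$\Theta_{\gamma^{j-l}}(t_l)\cdot\frac2j\log\frac rs\le(3+5m)A\;\Theta_{\gamma^{j-l-1}}(t_{l+1}).$$
Since $\Theta_1$ is a dimensional constant, it follows that $\Theta_{\gamma^j}(s^2)\le C(m)\big(A/\log(r/s)\big)^j$. Finally, $H(o,\cdot,s^2)\ge c(m)/V(s)$ on $B(s)$ by (2.1). ∎

To apply this to the Ricci form we need an approximate potential, which comes from the work of Ni and Tam.

**Lemma 3.3.** *The functions $u_t=-\int_0^tP_sR\,ds$ are smooth, and*
$$|i\partial\bar\partial u_t-\rho|\le C\,P_tR. \tag{3.4}$$

*Proof.* We use the following result of [N-T2]. Let $M$ be complete and noncompact with nonnegative bisectional curvature. Let a smooth closed real $(1,1)$-form be given whose norm has average $o(r^2)$ over $B(r)$. Then it is the initial value of a global solution $\eta(t)$ of the Hodge heat equation which remains closed. Moreover, the average of $|\eta|$ over $B(r)\times[0,t]$ is $o(r^2)$ for every $t$.

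By (2.8) and $|\rho|\le CR$, this applies to $\rho$. The function $\operatorname{tr}\eta$ solves the heat equation, and by the Bochner formula $|\eta|$ is a subsolution. Integrating against the heat kernel, which the growth bound permits, gives $\operatorname{tr}\eta(t)=P_tR$ and $|\eta(t)|\le P_t|\rho|\le CP_tR$. Since $\eta$ is closed, the Kähler identities give $\partial_t\eta=i\partial\bar\partial\operatorname{tr}\eta$. Therefore $\eta(t)=\rho-i\partial\bar\partial u_t$. ∎

*Proof of Theorem 1.2 (The lower bound).* Let $r\ge1$, $b=1/4$ and $u=u_{r^2}\le0$. By (3.4) and (2.2),
$$i\partial\bar\partial u\ge\rho-CS(2r^2)\,\omega\quad\text{on }B(r).$$
Again by (2.2), on $B(b)$ we have
$$-u\le C+C\int_1^{r^2}S(2t)\,dt .$$
The monotonicity of $tS(t)$ gives $r^2S(2r^2)\le CN(2r)$. Also $N(2r)\ge N(1)>0$. So Lemma 3.2 applies with $\theta=\rho$, $j=m$ and $A=CN(2r)$. Since $\int_{B(b)}\rho^m>0$, it yields
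$$a(s)\log\frac rs\le CN(2r)\qquad(b\le s\le r/2).$$
Replacing $r$ by $r/2$ proves (1.4) for $s\le r/4$. For $r/4<s\le r$ it follows from the case $s=r/4$, because $a(s)\le16\,a(r/4)$. ∎

*Proof of Theorem 1.1.* The upper bound is (2.8). For the lower bound we may assume that $r$ is large. Put $\lambda=(\log r)^{1/2m}$ and $t=r^2/\lambda^2$. By (2.1) and volume comparison,
$$H(o,\cdot,t)\le\frac{C\lambda^{2m}}{V(r)}\ \text{ on }B(r),\qquad H(o,\cdot,t)\le Ce^{-\lambda^2/C}H(o,\cdot,Ct)\ \text{ outside }B(r).$$
Thus
$$S(t)\le Ck(r)\log r+Ce^{-\lambda^2/C}S(Ct).$$
By Corollary 1.1,
$$S(t)\ge\frac{V(\sqrt t)^{-1/m}}{C\log r},\qquad S(Ct)\le C\,V(\sqrt t)^{-1/m}\log r .$$
Since $e^{-\lambda^2/C}(\log r)^2\to0$, the term containing $S(Ct)$ can be absorbed. As $V(\sqrt t)\le V(r)$, we get $k(r)\ge C^{-1}(\log r)^{-2}V(r)^{-1/m}$. ∎

We turn to the two remaining theorems.

*Proof of Theorem 1.3.* (i) Fix $b\le1/4$ such that the bisectional curvature is positive on the closure of $B(2b)$. By the maximum principle, $\sup_{B(\varrho)}u>\sup_{B(2b)}u$ for some $\varrho\ge1$. After multiplying $u$ by a constant, Lemma 2.1 applies with $\epsilon=0$. It gives a continuous plurisubharmonic function $\tilde u$ with $i\partial\bar\partial\tilde u\ge\delta\omega$ on $B(b)$. For $r\ge4\varrho$ it satisfies $\sup_{B(r/2)}\tilde u\le\sup_{B(r)}u$.

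Apply Lemma 3.2 on $B(r/2)$, with $j=m$ and with $\theta$ equal to $\delta\omega$ times a cut-off function supported in $B(b)$. We obtain
$$a(s)\log\frac r{2s}\le C\Big(\sup_{B(r)}u+C\Big)\qquad(b\le s\le r/4).$$
The remaining values of $s$ are handled as in the proof of Theorem 1.2, and bounded values of $r$ by enlarging $C$.

(ii) It suffices to find a continuous plurisubharmonic function $\varphi$, strictly plurisubharmonic near $o$, with
$$\varphi\le Cr^\alpha\log r\ \text{ on }B(r)\text{ for }r\ge2,\qquad\alpha=2-\beta/m. \tag{3.5}$$
Indeed, let $\chi$ be a cut-off function with small support, equal to $1$ near $o$. Solve $\bar\partial v_j=\bar\partial(\chi z^j)$ with the weight $q\varphi+(m+1)\chi\log|z|^2$, for $q$ large. Then $f_j=\chi z^j-v_j$ is holomorphic, $df_j(o)=dz^j$, and $\int_M|f_j|^2e^{-q\varphi}<\infty$. The required growth follows from (2.3).

If $\alpha=1$, apply Lemma 2.1 to a multiple of a Busemann function. This function is Lipschitz and nonconstant, and it is plurisubharmonic by (1.2).

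If $\alpha<1$, we solve the Poincaré-Lelong equation as in [N-T2]. By (1.5), $S(t)\le Ct^{\alpha/2-1}\log t$ for $t\ge4$. For $x\in B(r)$ and $t\ge r^2$, (2.2) gives
$$|P_tR(x)-P_tR(o)|\le Cr\,t^{-1/2}S(Ct),$$
and the right side is integrable at $t=\infty$. Hence $\varphi=\lim_{t\to\infty}\big(u_t-u_t(o)\big)$ exists locally uniformly. By (3.4), $i\partial\bar\partial\varphi=\rho$. On $B(r)$,
$$\varphi\le N(r)+Cr\int_{r^2}^\infty t^{-1/2}S(Ct)\,dt\le Cr^\alpha\log r .$$

(iii) The stated number is $\alpha_0=\limsup\log a(r)/\log r$. Applying (i) to a Busemann function gives $a(r)\le Cr$, so $0\le\alpha_0\le1$. Applying (i) to $\log|f|$ with $s=r$ shows that every nonconstant $f$ has order at least $\alpha_0$.

If $\alpha_0=1$, equality is attained by (ii) with $\beta=m$. If $\alpha_0<1$, the function $\varphi$ just constructed satisfies (3.5) for every $\alpha\in(\alpha_0,1)$. So the corresponding $f_j$ have order $\alpha_0$. ∎

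*Proof of Theorem 1.4.* Suppose $R\le C(1+d)^n$ with $n\ge1$. Let $t=4r^2$ and $x\in B(r)$. For $s\le r^{-n}$ we have $P_sR(x)\le Cr^n$ by (2.1). For $r^{-n}\le s\le t$, Lemma 3.1, (2.2) and (1.5) give
$$sP_sR(x)\le tP_tR(x)\le Cr^2S(8r^2)\le Ca(r)\log r .$$
Hence $u_t\ge-Ca(r)(\log r)^2$ on $B(r)$. Moreover $u_t\le0$, and $i\partial\bar\partial u_t\ge\rho-CS(8r^2)\omega$ on $B(2r)$. Now apply Lemma 3.2 on $B(2r)$, with $b=s=r$, $\theta=\rho$ and $A=Ca(r)(\log r)^2$. ∎

**Remarks.** (i) The potential $w$ enters only through Lemma 2.2 and the construction of $\tau$. In particular, Theorem 1.3(i) holds whenever the bisectional curvature is nonnegative everywhere and positive at one point.

(ii) Both sides of (1.4) have the right size when $a(r^2)\le Ca(r)$, as one sees by taking $s=\sqrt r$. We do not know whether the logarithmic factors in (1.3) can be removed in general.
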